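\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem*{theo:1}{Theorem 1}
\newtheorem*{theo:2}{Theorem 2}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\dFF}{\partial FF_N}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\title{The boundary of the free factor graph is highly connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $N\ge 3$, the Gromov boundary of the free factor graph of $F_N$ is $(N-3)$-connected and locally $(N-3)$-connected. This answers a question of Bestvina--Chaika--Hensel. We also show that its dimension lies between $N-2$ and $2N-4$, and that it is not $(2N-4)$-connected, so linear growth of the connectivity is best possible.
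\end{abstract}

\section*{Introduction}

The free factor graph $FF_N$ is one of the main analogues of the curve graph for $\Out(F_N)$. It is hyperbolic \cite{BF14}, and its Gromov boundary $\dFF$ is the space of equivalence classes of arational trees \cite{BR15,Ham12}. The goal of this paper is to show that $\dFF$ is highly connected, both globally and locally.

For surfaces, Gabai proved that if the curve complex has dimension $n$, then its boundary is $(n-1)$-connected and locally $(n-1)$-connected \cite{Gab14}. His proof takes place in the sphere of projective measured laminations, and the boundary of outer space is far from being a sphere. Bestvina--Chaika--Hensel proved that $\dFF$ is path connected and locally path connected for $N\ge 18$, by chaining together lamination spaces of surfaces. They asked whether higher connectivity properties hold in large rank \cite[Introduction, Question~2]{BCH}. To our knowledge, simple connectivity was not known in any rank.

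\medskip
We recall that a space is \emph{locally $n$-connected} if every neighborhood $\mathcal U$ of a point contains a neighborhood $\mathcal V$ of that point such that all maps $S^i\to\mathcal V$ with $0\le i\le n$ are nullhomotopic in $\mathcal U$. Since the free factor complex has dimension $N-2$, the following is the exact analogue of Gabai's theorem.

\begin{theo:1}
For all $N\ge 3$, the space $\dFF$ is $(N-3)$-connected and locally $(N-3)$-connected.
\end{theo:1}

Bestvina--Horbez--Wade proved that $\dim\dFF\le 2N-2$. They noted that Gabai's work gives the lower bound $3N/2-3$ when $N$ is even, and raised the problem of narrowing the gap \cite{BHW}. We improve the upper bound and give a lower bound in every rank.

\begin{theo:2}
For all $N\ge 3$, we have $N-2\le\dim\dFF\le 2N-4$, and $\dFF$ is not $(2N-4)$-connected.
\end{theo:2}

Our starting point is the proof by Bestvina--Horbez that the boundary of their Pacman compactification of outer space $CV_N$ is a $Z$-set \cite{BH}. They study a boundary point through the spheres in $CV_N$ that lie near it. These spheres are moved along canonical folding paths towards trees that split over a one-edge free splitting, where induction on the rank applies, and maps are then extended skeleton by skeleton. The first and last steps adapt directly to $\dFF$ (Section~\ref{sec-fill}). They allow us to fill a sphere in $\dFF$ by a disc whose interior lies in the spine $X$ of $CV_N$, and they also give the upper bound in Theorem~2.

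The main work is to push this disc back out to $\dFF$. Call a subset of $X$ \emph{$k$-avoidable} if the $k$-skeleton of $X$ can be moved arbitrarily far from it by maps of bounded displacement. The strategy is the following.
\begin{itemize}
\item By cutting along free splittings and inducting on the rank, we show that stabilizers of free factors are $(N-2)$-avoidable (Section~\ref{sec-stab}).
\item We deduce that the preimage in $X$ of any ball of $FF_N$ is $(N-2)$-avoidable (Section~\ref{sec-balls}). This preimage is an infinite union of cosets with complicated overlaps. We handle it by a Baire category argument in the compact space $\overline{CV_N}$.
\item A push of bounded displacement may still move the disc in the wrong direction. To prevent this, we first send the disc very far out along stabilizers of nearby free splittings, where bounded moves are almost invisible in $\overline{CV_N}$. We then iterate and pass to the limit (Section~\ref{sec-conn}).
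\end{itemize}

Several ideas are borrowed. Improving a map so that it misses countably many closed sets of nonarational objects, one after the other, is the scheme of \cite{Gab14,BCH}. Lemma~\ref{union} is modelled on the infinite union theorem for asymptotic dimension \cite{BD01}, as used in \cite{Osi05}. The criteria in Appendix~\ref{sec-app} are relative versions of standard arguments on connectivity at infinity, see \cite{BrM00}. The upper bound on the dimension follows the pattern of the bounds for $Z$-sets in \cite{BM91,GT13}.

\medskip
We do not determine the exact connectivity or the exact dimension.

\medskip\noindent
\textit{Question:} Is $\dFF$ the universal N\"obeling space of dimension $2N-4$?

\setcounter{tocdepth}{1}
\tableofcontents

\section{Filling spheres near the boundary}\label{sec-fill}

\subsection{Review: outer space and the free factor graph}

\paragraph*{Outer space.} Throughout, $N\ge 3$. We write $\Omega=\overline{CV_N}$ for the compact space of projective classes of very small $F_N$-trees, with the left action of $\Out(F_N)$, and we fix a metric $\rho$ on $\Omega$. The spine $X\subseteq CV_N$ is a contractible simplicial complex of dimension $2N-3$ \cite{CV86}. The kernel $\Gamma$ of $\Out(F_N)\to GL_N(\mathbb Z/6)$ is torsion-free, so it acts freely and cocompactly on $X$.

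\paragraph*{Arational trees.} A \emph{factor} is a nontrivial proper free factor of $F_N$, or its conjugacy class. For a factor $A$, let $K_A\subseteq\partial CV_N$ be the compact set of trees on which $A$ does not act freely and discretely. A tree in $\partial CV_N$ is \emph{arational} if it lies in no $K_A$. We write $T_A$ for the minimal $A$-invariant subtree of $T$.

A tree is \emph{indecomposable} if for all nondegenerate arcs $I,J$, the arc $J$ is covered by translates $g_1I,\dots,g_mI$ with each $g_iI\cap g_{i+1}I$ nondegenerate. Such a tree has dense orbits, and hence trivial arc stabilizers if it is very small. We will use the following facts.
\begin{enumerate}[(T1)]
\item In a very small $F_N$-tree, the number of orbits of directions at branch points, the number of conjugacy classes of maximal elliptic subgroups, and the ranks of these subgroups are bounded in terms of $N$ \cite{GL95}.
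\item Arational trees, in any rank at least $2$, are indecomposable \cite[Theorem~1.1]{Rey12}.
\item If a finitely generated free group has an indecomposable very small action, then a finitely generated subgroup that acts with dense orbits on a nondegenerate minimal subtree has finite index \cite{Rey11}.
\end{enumerate}

\paragraph*{The free factor graph.} The vertices of $FF_N$ are the factors, and its edges are given by inclusion. This graph is hyperbolic, and fully irreducible automorphisms act on it loxodromically. Sending a marked graph to a factor carried by a subgraph defines a coarsely equivariant map $\pi:CV_N\to FF_N$, which is coarsely Lipschitz on $X$. It takes folding paths to reparametrized quasi-geodesics with uniform constants. All of this is in \cite{BF14}. The next statement is \cite[Corollary~5.3 and Propositions~8.3--8.5]{BR15}, in the form given in \cite[Section~2.2]{BCH}.

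\begin{theo}[Bestvina--Reynolds]\label{BR}\leavevmode
\begin{enumerate}[(i)]
\item If $K_A\cap K_B\neq\emptyset$, then the distance between $A$ and $B$ in $FF_N$ is bounded in terms of $N$.
\item Extend $\pi$ to nonarational trees $T\in\partial CV_N$ by choosing a factor $A$ with $T\in K_A$. Then $\pi$ extends further to an equivariant surjection from the arational trees to $\dFF$, whose fibers $\Delta_\xi$ are finite-dimensional simplices. For $\xi\in\dFF$ and a sequence $T_i\in\Omega$, we have $\pi(T_i)\to\xi$ if and only if all accumulation points of $(T_i)$ lie in $\Delta_\xi$.
\end{enumerate}
\end{theo}

We fix a vertex $o\in FF_N$ and write $(\cdot|\cdot)$ for Gromov products at $o$. For points of $\Omega$, and in particular of $X$, these are computed after applying $\pi$.

\subsection{Contracting along folding paths}

\begin{lemma}\label{fill}
There is $C$ such that for all $j\ge1$, every map $f:S^{j-1}\to X$ extends to a map $D^j\to X$ whose $\pi$-image lies within $C$ of the union of all geodesics between points of $\pi f(S^{j-1})$.
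\end{lemma}

\begin{proof}
Collapse a maximal tree in one of the graphs of $f(S^{j-1})$ to get a rose $R$, with basis $a_1,\dots,a_N$. For $T\in CV_N$, choose a point $b(T)$ on the axis of $a_1$, continuously in $T$ \cite[Corollary~1.7]{BH}. Sending a base vertex to $b(T)$ defines a morphism $R_T\to T$, where $R_T$ is the universal cover of $R$ with suitable positive edge lengths. It is optimal because it is isometric on the axis of $a_1$.

The canonical folding path directed by this morphism stays in outer space and depends continuously on $T$, see \cite{GL07} and \cite[Proposition~1.1 and Remark~1.4]{BH}. Running it backwards, and then moving linearly in the simplex of $R$, contracts $CV_N$ to a point. The track of $T$ projects uniformly close to a geodesic from $\pi(T)$ to $\pi(R)$. Finally, compose with the retraction $CV_N\to X$, which changes $\pi$ by a bounded amount.
\end{proof}

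By hyperbolicity, if $(f(z)|\xi)\ge r$ on $S^{j-1}$ for some $\xi\in\dFF$, then the extension satisfies the same inequality up to a uniform additive error.

\begin{cor}\label{extend}
For every $j$ there is $C$ with the following property. Let $L$ be a finite complex of dimension at most $j$, let $L_0$ be a subcomplex, and let $\phi:L\to\dFF$ be continuous. Then every map $f:L_0\to X$ with $(f(z)|\phi(z))\ge r$ on $L_0$ extends to $L$ so that $(f(z)|\phi(z))\ge r-C$ on $L$.
\end{cor}

\begin{proof}
Subdivide $L$ until $(\phi(z)|\phi(z'))\ge r$ whenever $z,z'$ lie in a common simplex. Send each vertex $v\notin L_0$ to a point with $(f(v)|\phi(v))\ge r$, and extend over the skeleta by Lemma~\ref{fill}. Each dimension costs a uniform constant.
\end{proof}

\section{Stabilizers of free factors are avoidable.}\label{sec-stab}

\subsection{Avoidable subsets}

A group $G$ is \emph{of type F} if it acts freely and cocompactly on a contractible simplicial complex $X_G$. We give $X_G$ an invariant path metric in which simplices have diameter at most $1$, and identify $G$ with an orbit. We write $N_R$ for closed $R$-neighborhoods.

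\begin{de}
Let $k\ge0$ and $C\subseteq X_G$. An \emph{$R$-push off $C$} is a homotopy $h_t:X_G^{(k)}\to X_G$ that starts at the inclusion, whose tracks have uniformly bounded diameter, and such that the image of $h_1$ misses $N_R(C)$. A bound on the diameters of the tracks is a \emph{size} of $h$. The set $C$ is \emph{$k$-avoidable} if $R$-pushes off $C$ exist for all $R$. By convention every set is $(-1)$-avoidable.
\end{de}

Avoidability passes to subsets and to bounded neighborhoods. For a subgroup $P\le G$, it does not depend on $X_G$, and it is unchanged when $G$ and $P$ are replaced by subgroups of finite index. So it makes sense when $G$ is virtually of type F. Subgroups of infinite index are $0$-avoidable.

By simplicial approximation, $h_1$ can be moved into $X_G^{(k)}$ by moving points at most $1$. Pushes can therefore be composed:
\begin{equation}\label{compose}
\parbox{.85\textwidth}{\itshape an $(R+D+1)$-push off $C'$, followed by an $R$-push off $C$ of size $D$, is an $R$-push off $C\cup C'$.}
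\end{equation}

The following two criteria are proved in Appendix~\ref{sec-app}.

\begin{lemma}\label{fibration}
Let $1\to K\to G\to Q\to 1$ be an exact sequence of groups that are virtually of type F. Let $P\le G$ be a subgroup whose image in $Q$ is $k$-avoidable, with $k\ge -1$. Then
\begin{enumerate}[(i)]
\item $P$ is $k$-avoidable, and
\item if $P\cap K$ has infinite index in $K$, then $P$ is $(k+1)$-avoidable.
\end{enumerate}
\end{lemma}

For the second criterion, let $G$ be of type F, acting on a simplicial complex $Y$ with simplex stabilizers $G_\Delta$ that are virtually of type F. Let $f:X_G^{(k)}\to Y$ be an equivariant map. Such a map exists if $Y$ is $(k-1)$-connected. After subdividing $X_G^{(k)}$ we may assume that $f$ is simplicial. For a simplex $\Delta$ in the image of $f$, let $W_\Delta$ be the union of the closed simplices whose image contains $\Delta$.

\begin{lemma}\label{covering}
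Let $P\le G$. Assume that for every simplex $\Delta$ in the image of $f$, the group $P\cap G_\Delta$ is $(k-\dim\Delta)$-avoidable in $G_\Delta$. Then $P$ is $k$-avoidable.

More precisely, there is $D$ such that for every $R$, some $R$-push $h$ off $P$ has the following property: for each $x\in X_G^{(k)}$ there is a vertex $\sigma$ of $Y$ with $x\in W_\sigma$ and $h_1(x)\in N_D(W_\sigma)$.
\end{lemma}

\subsection{Complexes of odd spheres}

\paragraph*{Sphere systems.} We refer to \cite{Hat95,HV04} for the following. Let $M_{n,s}$ be the connected sum of $n$ copies of $S^1\times S^2$, with $s$ open balls removed. Let $G_{n,s}$ be its mapping class group, fixing the boundary, modulo twists along spheres. These groups are virtually of type F. We have $G_{n,0}=\Out(F_n)$ and $G_{n,1}=\mathrm{Aut}(F_n)$. The group $G_{0,s}$ is trivial, and $G_{1,2}$ is virtually $\mathbb Z$. If $n\ge2$ or $s\ge1$, capping off a boundary sphere gives an exact sequence
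\begin{equation}\label{birman}
1\to F_n\to G_{n,s+1}\to G_{n,s}\to 1,
\end{equation}
whose kernel pushes that sphere along loops.

The \emph{sphere complex} of $M=M_{n,s}$ has a simplex for each isotopy class of systems $\Delta$ of disjoint, pairwise nonisotopic spheres, none of which bounds a ball or is parallel to the boundary. If $\Delta$ cuts $M$ into pieces $M_{n_i,s_i}$, then its link is the join of their sphere complexes, and its stabilizer contains $\prod G_{n_i,s_i}$ with finite index. The subcomplex $Y(M)$ of systems with connected complement is $(n-2)$-connected \cite{Hat95}. The spine $X$ is the realization of the poset of systems in $M_{N,0}$ all of whose pieces are simply connected.

\paragraph*{Link arguments.} We will use \cite[Section~2.1]{HV17} in the following form. Suppose that some simplices of a complex $L$ are called \emph{bad}, and that the join of two bad faces of a simplex is bad. Let $L_0$ be the subcomplex of simplices with no bad face. The \emph{good link} of a bad simplex $\Delta$ consists of the simplices $\Delta'$ in its link such that all bad faces of $\Delta\cup\Delta'$ lie in $\Delta$. If the good link of each bad $\Delta$ is $(m-\dim\Delta-1)$-connected, then $(L,L_0)$ is $m$-connected.

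\paragraph*{Odd spheres.} Let $c$ be a linear form on $H_2(M;\mathbb Z/2)$, for instance intersection with a loop or with a path between boundary spheres. A sphere is \emph{odd} if $c$ takes the value $1$ on it, and \emph{even} otherwise. The number of odd boundary spheres is even. Let $E(M)$ be the complex of systems of odd spheres, and let $Y_c(M)=Y(M)\cap E(M)$. We restrict $c$ to pieces of $M$ without changing notation. These complexes are useful because they are invariant under a subgroup of finite index.

\begin{lemma}\label{odd}
Let $M=M_{n,s}$.
\begin{enumerate}[(i)]
\item The pair $(E(M),Y_c(M))$ is $(n-1)$-connected.
\item If some boundary sphere is odd, then $E(M)$ and $Y_c(M)$ are $(n-2)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $(n,s)$ in the lexicographic order. There is nothing to prove when $n=0$.

(i) Call a simplex of $E(M)$ bad if its dual graph has no loop edge. The simplices with no bad face are those of $Y_c(M)$. Let $\Delta$ be bad, of dimension $j$, with pieces $M_i=M_{n_i,s_i}$. Its good link is the join of the complexes $Y_c(M_i)$. Each piece has an odd boundary sphere, and $(n_i,s_i)<(n,s)$, so this join is $(\sum n_i-2)$-connected. The dual graph has $j+1$ edges and at least two vertices, so $\sum n_i\ge n-j$. This proves (i).

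(ii) Let $Z$ be the complex of systems whose even spheres have connected complement. It contains $E(M)$ and $Y(M)$. We claim that $(Z,E(M))$ is $(n-1)$-connected. Together with (i), this shows that $(Z,Y_c(M))$ is $(n-1)$-connected. The inclusion $Y_c(M)\to Z$ factors through $Y(M)$, so $Y_c(M)$ is $(n-2)$-connected. By (i), so is $E(M)$.

To prove the claim, call a simplex of $Z$ bad if all its spheres are even. The good link of a bad $j$-simplex is $E(M')$, where $M'$ is the cut manifold, of rank $n'=n-j-1$. We must show that $E(M')$ is $(n'-1)$-connected.

The manifold $M'$ has at least two odd and two even boundary spheres. Let $x$ be an odd one and $z$ an even one, and let $M''$ be obtained by capping off $z$. The form $c$ descends to $M''$, and $E(M'')$ is $(n'-2)$-connected by induction. Call a vertex of $E(M')$ \emph{special} if it cuts off a three-holed sphere containing $z$ and one other boundary sphere. No two special vertices are adjacent, and the link of each is isomorphic to $E(M'')$. Fix a special vertex $\tau$ that encloses $z$ and $x$. Let $E_0$ be the subcomplex spanned by the nonspecial vertices.

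As in \cite[Section~2]{Hat95}, the complex $E_0$ deformation retracts onto the link of $\tau$. Indeed, a point of $E_0$ amounts to a weighted system in $E(M'')$, together with the position of a fixed lift of $z$ in the dual metric tree of the universal cover. Slide this position along the geodesic to the position of the lift of $x$ determined by $\tau$. Parities do not change, because $z$ is even.

So the union of $E_0$ and the star of $\tau$ is contractible. The complex $E(M')$ is obtained from it by attaching cones along $(n'-2)$-connected subcomplexes. It is therefore $(n'-1)$-connected.
\end{proof}

\subsection{Induction on the rank}

\begin{prop}\label{path}
Let $n\ge1$, and let $\gamma$ be a homotopy class of paths joining two distinct boundary spheres of $M_{n,s}$. Then the stabilizer of $\gamma$ is $(n-1)$-avoidable in $G_{n,s}$.
\end{prop}

\begin{proof}
We use induction on $n$. By \eqref{birman} and Lemma~\ref{fibration}(i), we may assume that $s=2$. Let $x,y$ be the boundary spheres of $M=M_{n,2}$, and let $P$ be the stabilizer of $\gamma$. If $n=1$ then $P$ is finite and $G_{1,2}$ is infinite, as required. Assume $n\ge2$.

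Let $c$ be intersection with $\gamma$, and let $G\le G_{n,2}$ be a torsion-free subgroup of finite index that preserves $c$. By Lemma~\ref{odd}, there is an equivariant map $X_G^{(n-1)}\to Y_c(M)$. The $(n-1)$-simplices of $Y_c(M)$ have finite stabilizers, so we need to remove them. For each such simplex $\Delta$, choose a sphere $\sigma_1\in\Delta$ and a sphere $\tau$, disjoint from $\Delta$, that encloses $x$ and the two sides of $\sigma_1$. Then $\tau$ is odd, and it cuts $M$ into $M_{1,2}$ and $M_{n-1,2}$. Make these choices equivariantly, and replace $\Delta$ by the cone $\tau*\partial\Delta$. This gives a $G$-invariant subcomplex $Y'\subseteq E(M)$, and an equivariant map $X_G^{(n-1)}\to Y'$.

We check the hypothesis of Lemma~\ref{covering} for a $j$-simplex $\Delta$ of $Y'$. When $\gamma$ is in minimal position, $\Delta$ cuts it into segments whose homotopy classes in the pieces are well defined. They are fixed by a finite index subgroup $P_\Delta$ of $P\cap G_\Delta$. All boundary spheres of all pieces are odd. So each of them is joined by a segment to a different boundary sphere of its piece.

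\smallskip\noindent\textbf{Case 1:} \textit{$\Delta\in Y_c(M)$ and $j\le n-2$.} There is one piece, of rank $r=n-1-j\ge1$, and it has at least four boundary spheres. Take a segment joining distinct spheres $x_1,x_2$, and a segment joining a third sphere $x_3$ to a sphere other than $x_3$. Cap off $x_3$. The image of $P_\Delta$ fixes the first segment, so it is $(r-1)$-avoidable by induction. Since $P_\Delta$ fixes the second segment, it meets the kernel of \eqref{birman} trivially. By Lemma~\ref{fibration}(ii), it is $r$-avoidable.

\smallskip\noindent\textbf{Case 2:} \textit{$\Delta$ consists of a sphere $\tau$ as above and $j$ spheres of the corresponding $(n-1)$-simplex.} There are two pieces, of ranks $r_1\le 1$ and $r_2\le n-1$, with $r_1+r_2=n-j$. The image of $P_\Delta$ in the group of the second piece is $(r_2-1)$-avoidable, by induction or because $r_2=0$. If $r_1=1$, the group of the first piece is $G_{1,2}$, and it meets $P_\Delta$ in a finite group. By Lemma~\ref{fibration}, the group $P_\Delta$ is $(r_1+r_2-1)$-avoidable.

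\smallskip
In both cases $P_\Delta$ is $(n-1-j)$-avoidable, and Lemma~\ref{covering} applies.
\end{proof}

\begin{theo}\label{stab}
Let $n\ge2$, and let $A$ be a nontrivial proper free factor of $F_n$. Then the stabilizer $P$ of its conjugacy class is $(n-2)$-avoidable in $\Out(F_n)$.
\end{theo}

\begin{proof}
We use induction on $n$. Let $a\in A$ be primitive, and let $c$ be intersection with $a$ in $M=M_{n,0}$. Let $G\le\Out(F_n)$ be a torsion-free subgroup of finite index that preserves $c$, and let $X_G$ be the spine. Every system with simply connected pieces contains an odd sphere. Forgetting the even spheres therefore gives an equivariant map $X_G\to E(M)$. By Lemma~\ref{odd}(i), we get an equivariant map
\begin{equation}\label{toY}
X_G^{(n-2)}\to Y_c(M).
\end{equation}
Let $\Delta\in Y_c(M)$ have dimension $j\le n-2$. Its only piece has rank $r=n-1-j\ge1$. By Lemma~\ref{covering}, it is enough to show that $P\cap G_\Delta$ is $(r-1)$-avoidable.

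Let $T$ be the tree dual to $\Delta$. For a vertex $w$ of $T_A$, let $B_w$ be its stabilizer in $F_n$. Then $A_w=A\cap B_w$ is a free factor of $B_w$. The \emph{type} of a direction at $w$ is its $B_w$-orbit, so types correspond to boundary spheres of the piece. Elements of $P\cap G_\Delta$ have representatives that preserve $A$. These act on $T_A$, and a subgroup $P_\Delta$ of finite index acts trivially on the finite graph $A\backslash T_A$. So for any edge $e$ of $T_A$, each element of $P_\Delta$ has a representative that preserves $A$ and fixes $e$ pointwise.

\smallskip\noindent\textbf{Case 1:} \textit{Some $A_w$ is trivial, and $T_A$ has two directions of different types at $w$.} A representative that fixes one of these directions also fixes the other, because the directions at $w$ inject into $A\backslash T_A$. So $P_\Delta$ fixes a path between two distinct boundary spheres of the piece, and Proposition~\ref{path} applies.

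\smallskip\noindent\textbf{Case 2:} \textit{Some $A_w$ is nontrivial and proper in $B_w$.} Then $r\ge2$. Choose a direction of $T_A$ at $w$, and cap off all boundary spheres except the one given by its type. The image of $P_\Delta$ in $G_{r,1}=\mathrm{Aut}(B_w)$ preserves $A_w$. The stabilizer of $A_w$ in $\mathrm{Aut}(B_w)$ has $(r-2)$-avoidable image in $\Out(B_w)$, by induction. It meets the inner automorphisms in $A_w$, which has infinite index. By Lemma~\ref{fibration}, this stabilizer is $(r-1)$-avoidable, and so is $P_\Delta$.

\smallskip
We show that one of these cases occurs. If not, every vertex $w$ of $T_A$ is either \emph{full}, meaning that $A_w=B_w$, or has all its directions in $T_A$ of the same type. If there is no full vertex, the axis of $a$ crosses lifts of a single sphere, in alternating directions. Then that sphere is even, a contradiction.

So let $w$ be full. Since $A$ is malnormal, the full vertices form the orbit $Aw$. They cut the segment $[w,aw]$ into subsegments, each of which crosses lifts of only one sphere. Every $\sigma\in\Delta$ is odd, so it occurs for some subsegment $[a_1w,a_2w]$ with $a_1,a_2\in A$. Let $B_\sigma>B_w$ be the vertex group, of rank $r+1$, obtained by collapsing the edges dual to $\sigma$. Then $a_1^{-1}a_2\in (A\cap B_\sigma)\setminus B_w$. Thus $A\cap B_\sigma$ is a free factor of $B_\sigma$ that properly contains the corank one factor $B_w$, so $B_\sigma\le A$. The groups $B_\sigma$ generate $F_n$, so $A=F_n$, a contradiction.
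\end{proof}

\section{Balls in the free factor graph are avoidable.}\label{sec-balls}

In Sections~\ref{sec-balls} and~\ref{sec-conn} we set $k=N-2$, and all pushes are defined on $X^{(k)}$. The goal of this section is the following.

\begin{theo}\label{balls}
Every subset of $X$ with bounded image in $FF_N$ is $k$-avoidable.
\end{theo}

\subsection{Negligible sets of trees}

Fix a vertex $T_0\in X$, and identify $\Gamma$ with $\Gamma T_0$. For $U\subseteq\Omega$, let
$$C(U)=\{g\in\Gamma\mid g^{-1}T_0\in U\}.$$

\begin{de}
A compact set $Z\subseteq\Omega$ is \emph{negligible} if for every $R$, there are an open set $U\supseteq Z$ and an $R$-push off $C(U)$.
\end{de}

The neighborhood $U$ is allowed to depend on $R$, and this is essential below. Compact subsets of negligible sets are negligible. By \eqref{compose}, so are finite unions of negligible sets.

\begin{lemma}\label{countable}
A compact set $Z$ that is covered by countably many negligible sets $Z_i$ is negligible.
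\end{lemma}

\begin{proof}
We start with an observation. Let $V$ be compact and let $V_0\subseteq V$ be negligible. If all compact subsets of $V\setminus V_0$ are negligible, then so is $V$. Indeed, given $R$, choose an open set $U_0\supseteq V_0$ and an $R$-push off $C(U_0)$, of size $D$. Then choose an open set $U_1\supseteq V\setminus U_0$ and an $(R+D+1)$-push off $C(U_1)$. By \eqref{compose} we get an $R$-push off $C(U_0\cup U_1)$.

Let $O$ be the set of points of $Z$ that have a negligible compact neighborhood in $Z$. It is open in $Z$, and its compact subsets are negligible. Suppose that $Z'=Z\setminus O$ is nonempty. By Baire's theorem, some $z\in Z'$ has a compact neighborhood $V$ in $Z$ such that $V\cap Z'$ is contained in one of the $Z_i$. By the observation $V$ is negligible, so $z\in O$, a contradiction. Hence $Z=O$.
\end{proof}

\begin{lemma}\label{union}
Let $Z\subseteq\Omega$ be compact, and let $P\le\Gamma$ be $k$-avoidable. If $Z\cap gZ$ is negligible for all $g\in\Gamma\setminus P$, then $Z$ is negligible.
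\end{lemma}

\begin{proof}
Given $R$, let $h$ be an $R$-push off $P$, of size $D$, and let $L=R+D+1$. Let $S$ be the finite set of elements of $\Gamma\setminus P$ that move $T_0$ at most $2L$. The set $\bigcup_{s\in S}(Z\cap sZ)$ is negligible, so it has an open neighborhood $U'$ with an $L$-push off $C(U')$. By compactness there is an open set $U\supseteq Z$ with $U\cap sU\subseteq U'$ for all $s\in S$. Let $Q=C(U)\setminus C(U')$. By \eqref{compose}, it is enough to find an $R$-push off $Q$ of size $D$.

If $g$ and $gs$ belong to $Q$, then $g^{-1}T_0\in (U\cap sU)\setminus U'$, so $s\notin S$. Therefore the intersections $Q_i=Q\cap g_iP$ of $Q$ with the distinct cosets of $P$ are more than $2L$ apart. Let $\chi_i:X\to[0,1]$ be a continuous function equal to $1$ on $N_{R+D}(Q_i)$ and to $0$ outside $N_L(Q_i)$. The homotopies
$$(x,t)\mapsto g_i\,h_{t\chi_i(x)}(g_i^{-1}x)$$
have disjoint supports, so they combine into one homotopy of size $D$. Points of $N_{R+D}(Q_i)$ end up outside $N_R(g_iP)$. All other points move too little to reach $N_R(Q_i)$. So this is an $R$-push off $Q$.
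\end{proof}

\subsection{The sets $K_A$ are negligible.}

\begin{lemma}\label{rank-one}
If $A$ has rank $1$, then $K_A$ is negligible.
\end{lemma}

\begin{proof}
For a tree $T$ in which some primitive element is elliptic, let $\calh(T)$ be the set of its maximal elliptic subgroups. By (T1), only countably many sets $\calh$ arise in this way. We write $\calh\le\calh'$ if each member of $\calh$ is contained in a member of $\calh'$. This is a partial order.

Ascending chains $\calh_1\le\calh_2\le\dots$ stabilize. Indeed, call a subgroup \emph{stable} if it belongs to $\calh_i$ for all large $i$. An ascending chain of subgroups of $F_N$ of bounded rank stabilizes \cite{Tak51}, so each member of each $\calh_i$ lies in a stable subgroup. By (T1) there are finitely many conjugacy classes of stable subgroups, so for large $i$ they all belong to $\calh_i$. By maximality they are then its only members.

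Let $Z_\calh\subseteq\Omega$ be the compact set of trees in which all members of $\calh$ are elliptic. These sets cover $K_A$, so by Lemma~\ref{countable} it is enough to show that they are negligible. If not, choose $\calh$ maximal such that $Z_\calh$ is not negligible. Let $P$ be the stabilizer of $\calh$ in $\Gamma$.

The group $P$ preserves the nonempty set of rank one factors contained in members of $\calh$. This set is bounded in $FF_N$ by Theorem~\ref{BR}(i), so $P$ contains no fully irreducible element. By the Handel--Mosher alternative, which holds for arbitrary subgroups \cite{HM20,Hor16}, a finite index subgroup of $P$ fixes a factor. By Theorem~\ref{stab}, the group $P$ is $k$-avoidable.

Let $g\in\Gamma\setminus P$ and $T\in Z_\calh\cap gZ_\calh$. Then $\calh(T)\ge\calh$ and $\calh(T)\ge g\calh$. If $\calh(T)=\calh$, we get an infinite chain $\calh<g^{-1}\calh<g^{-2}\calh<\dots$, which is impossible. So $Z_\calh\cap gZ_\calh$ is covered by the sets $Z_{\calh'}$ with $\calh'>\calh$, and it is negligible by Lemma~\ref{countable}. By Lemma~\ref{union}, the set $Z_\calh$ is negligible, a contradiction.
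\end{proof}

\begin{lemma}\label{count}
There is $m=m(N)$ with the following property. Let $r\ge2$, and let $T\in\Omega$ lie in no $K_B$ with $B$ of rank less than $r$. Then $T\in K_A$ for at most $m$ conjugacy classes of factors $A$ of rank $r$.
\end{lemma}

\begin{proof}
For such an $A$, the tree $T_A$ is an arational $A$-tree, so it is indecomposable by (T2). Suppose that $A$ and $A'$ are two such subgroups and that $T_A\cap T_{A'}$ contains a nondegenerate arc. Let $H=\langle A,A'\rangle$. Any two of the $H$-translates of $T_A$ and $T_{A'}$ are joined by a chain of such translates with nondegenerate overlaps. So their union is an indecomposable $H$-tree. By (T3), the subgroup $A$ has finite index in $H$. It is also a free factor of $H$, so $A=H$. Similarly $A'=H$.

Each $T_A$ contains a direction at a branch point of $T$. We have just shown that nonconjugate factors cannot contain directions in the same orbit. The lemma follows from (T1).
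\end{proof}

\begin{prop}\label{KA}
For every factor $A$, the set $K_A$ is negligible.
\end{prop}

\begin{proof}
We use induction on the rank $r$ of $A$, starting from Lemma~\ref{rank-one}. Let $r\ge 2$. For a nonempty finite set $\cala$ of conjugacy classes of factors of rank $r$, let $Z_\cala=\bigcap_{A\in\cala}K_A$. We show that $Z_\cala$ is negligible by downward induction on $|\cala|$.

If $|\cala|>m$, then $Z_\cala$ is covered by sets $K_B$ of smaller rank, and Lemma~\ref{countable} applies. Otherwise, let $P$ be the stabilizer of $\cala$ in $\Gamma$. It is $k$-avoidable by Theorem~\ref{stab}. For $g\notin P$ we have $Z_\cala\cap gZ_\cala=Z_{\cala\cup g\cala}$ and $|\cala\cup g\cala|>|\cala|$, so Lemma~\ref{union} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{balls}]
The given subset lies in a bounded neighborhood of a set $C\subseteq\Gamma$ whose elements move $o$ a bounded distance. Their inverses do so too. By Theorem~\ref{BR}(ii), the closure $Z$ of $\{g^{-1}T_0\mid g\in C\}$ in $\Omega$ contains no arational tree. So $Z$ is covered by the sets $K_A$ and the points of $\Gamma T_0$. Each of these points is negligible, by Lemma~\ref{union} with $P=1$. By Proposition~\ref{KA} and Lemma~\ref{countable}, the set $Z$ is negligible. Since $C\subseteq C(U)$ for every $U\supseteq Z$, the set $C$ is $k$-avoidable.
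\end{proof}

\section{The boundary is $(N-3)$-connected and locally $(N-3)$-connected.}\label{sec-conn}

\subsection{General strategy}

Fix a $\Gamma$-equivariant map $X^{(k)}\to Y(M_{N,0})$, as in \eqref{toY}, and define the sets $W_\sigma$ as in Lemma~\ref{covering}. They form a locally finite cover of $X^{(k)}$. A nonseparating sphere $\sigma$ is dual to a one-edge free splitting, whose vertex group $A_\sigma$ is a factor of rank $N-1$. For $x\in X^{(k)}$, let
$$\Lambda(x)=\bigcup_{\sigma\,:\,x\in W_\sigma}K_{A_\sigma}.$$
This is a nonempty compact subset of $\partial CV_N$, and $\Lambda(gx)=g\Lambda(x)$ for $g\in\Gamma$. On a compact subset of $X^{(k)}$, the function $\Lambda$ takes finitely many values. By cocompactness, $A_\sigma$ is uniformly close to $\pi(x)$ when $x\in W_\sigma$. So Theorem~\ref{BR}(i) gives the following.
\begin{enumerate}[($\Lambda$1)]
\item If $T\in\Lambda(x)$, then $\pi(T)$ is uniformly close to $\pi(x)$.
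\item If $\pi(x)$ is far enough from a factor $B$, then $\Lambda(x)\cap K_B=\emptyset$.
\end{enumerate}

We will push a disc out in infinitely many steps, in such a way that the sets $\Lambda$ are almost nested. One step is provided by the next proposition. For subsets of $\Omega$, the notation $N_\eps$ refers to the metric $\rho$.

\begin{prop}\label{step}
Let $L\subseteq X^{(k)}$ be compact, let $\eps>0$, and let $B_1,\dots,B_m$ be factors. Then there is a continuous map $u:L\to X^{(k)}$ such that for all $x\in L$,
$$\Lambda(u(x))\subseteq N_\eps(\Lambda(x))\qquad\text{and}\qquad \Lambda(u(x))\cap(K_{B_1}\cup\dots\cup K_{B_m})=\emptyset .$$
\end{prop}

We first derive Theorem~1 from it. Nesting in $\Omega$ is turned into control in $FF_N$ by the following lemma.

\begin{lemma}\label{uniform}
Let $Q\subseteq\dFF$ be compact and let $r\ge0$. There are $r'=r'(Q,r)\ge r$ and $\eps=\eps(Q,r)>0$ such that for all $\xi\in Q$, $x\in X^{(k)}$ and $T\in N_\eps(\Lambda(x))$, the inequality $(x|\xi)\ge r'$ implies $(T|\xi)\ge r$.
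\end{lemma}

\begin{proof}
If not, there are sequences $\xi_i\to\xi$ in $Q$, $x_i\in X^{(k)}$, $S_i\in\Lambda(x_i)$ and $T_i\in\Omega$, with $\pi(x_i)\to\xi$, $\rho(S_i,T_i)\to0$ and $(T_i|\xi_i)<r$. By ($\Lambda$1) we have $\pi(S_i)\to\xi$. Applying Theorem~\ref{BR}(ii) in both directions gives $\pi(T_i)\to\xi$. So $(T_i|\xi_i)\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~1 assuming Proposition~\ref{step}]
Let $1\le j\le k$, let $\phi:S^{j-1}\to\dFF$ be continuous, and let $Q$ be its image. Let $D_m\subseteq D^j$ be the concentric closed disc of radius $1-2^{-m}$, for $m\ge 1$. Write $\bar z=z/|z|$. Enumerate the factors as $B_1,B_2,\dots$, and fix a parameter $t\ge0$.

\paragraph*{Construction.} We construct maps $f_m:D_m\to X^{(k)}$ and numbers $\eps_m>0$ with $\eps_{m+1}\le\eps_m/2$, such that
\begin{enumerate}[(a)]
\item $\Lambda(f_{m+1}(z))\subseteq N_{\eps_m/2}(\Lambda(f_m(z)))$ for $z\in D_m$,
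\item $\rho(\Lambda(f_{m+1}(z)),K_{B_l})>\eps_{m+1}$ for $z\in D_m$ and $l\le m$,
\item $(f_{m+1}(z)|\phi(\bar z))\ge t+m$ for $z\in D_{m+1}\setminus D_m$,
\item $(f_m(z)|\phi(\bar z))\ge r'(Q,t+m+C)$ for $z\in\partial D_m$, and $\eps_m\le\eps(Q,t+m+C)$.
\end{enumerate}
Here $C$ is a constant large enough to absorb the errors in ($\Lambda$1), in Corollary~\ref{extend}, and in simplicial approximation. All domains have dimension at most $k$, so the maps given by Section~\ref{sec-fill} can be taken in $X^{(k)}$.

Define $f_1$ on $\partial D_1$ by Corollary~\ref{extend}, so that (d) holds, and extend it by Lemma~\ref{fill}. Take $\eps_1$ as small as we like. Given $f_m$, apply Proposition~\ref{step} to $f_m(D_m)$, with $\eps_m/2$ and $B_1,\dots,B_m$, and let $f_{m+1}=u\circ f_m$ on $D_m$. By (d), Lemma~\ref{uniform} and ($\Lambda$1), on $\partial D_m$ we have $(f_{m+1}(z)|\phi(\bar z))\ge t+m+C$ up to a uniform error. Define $f_{m+1}$ on $\partial D_{m+1}$ so that (d) holds, and extend it over the annulus by Corollary~\ref{extend}. This gives (c). Since $\Lambda$ takes finitely many values on $f_{m+1}(D_m)$, we can choose $\eps_{m+1}$ so that (b) and (d) hold.

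\paragraph*{The limit.} Let $z$ be an interior point of $D^j$. Choose a point in each set $\Lambda(f_m(z))$, for $m$ large, and let $T(z)\in\partial CV_N$ be an accumulation point of this sequence. By (a),
\begin{equation}\label{near}
\rho(T(z),\Lambda(f_m(z)))\le\eps_m\qquad\text{whenever } z\in D_m .
\end{equation}
By (b), the tree $T(z)$ lies in no $K_{B_l}$, so it is arational. Extend $\phi$ by setting $\phi(z)=\pi(T(z))\in\dFF$. By \eqref{near}, some points of the sets $\Lambda(f_m(z))$ converge to $T(z)$. So $\pi(f_m(z))\to\phi(z)$, by Theorem~\ref{BR}(ii) and ($\Lambda$1).

\paragraph*{Continuity.} By \eqref{near} and Lemma~\ref{uniform}, if $z_i\in D_{m_i}$ with $m_i\to\infty$ and $\pi(f_{m_i}(z_i))\to\xi\in\dFF$, then $\phi(z_i)\to\xi$. Let $z_i\to z$, where the $z_i$ are interior points.

If $z$ is interior, let $m_i\to\infty$ so slowly that $f_{m_i}(z_i)$ is eventually within distance $1$ of $f_{m_i}(z)$. Then $\pi(f_{m_i}(z_i))\to\phi(z)$. If $z\in S^{j-1}$, let $m_i$ be the least index with $z_i\in D_{m_i}$. Then $\pi(f_{m_i}(z_i))\to\phi(z)$ by (c). In both cases $\phi(z_i)\to\phi(z)$. So $\phi$ is continuous on $D^j$, and $\dFF$ is $(k-1)$-connected.

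\paragraph*{Local control.} Let $\xi\in\dFF$ and $r\ge0$. Let $r'=r'(\{\xi\},r)$, and let $t$ exceed $r'$ by a large uniform constant. Suppose that $(\phi(z)|\xi)\ge t$ on $S^{j-1}$, and run the construction with $\eps_1\le\eps(\{\xi\},r)$. By (d) and Lemma~\ref{fill}, we have $(f_1(z)|\xi)\ge r'$ on $D_1$. By (c), we have $(f_{m+1}(z)|\xi)\ge r'$ on $D_{m+1}\setminus D_m$. By \eqref{near} and Lemma~\ref{uniform}, it follows that $(\phi(z)|\xi)\ge r$ on all of $D^j$. So $\dFF$ is locally $(k-1)$-connected, and $k-1=N-3$.
\end{proof}

\subsection{Escaping along free splittings, and proof of Proposition~\ref{step}}

\begin{lemma}\label{proper}
Let $A$ be a factor of rank $N-1$. The stabilizer of $A$ in $\Out(F_N)$ acts properly discontinuously on $\Omega\setminus K_A$.
\end{lemma}

\begin{proof}
Choose a basis $a_1,\dots,a_{N-1},b$ of $F_N$ such that the $a_i$ generate $A$. Normalize the trees outside $K_A$ so that $A\backslash T_A$ has volume $1$. This normalization is continuous and invariant under the stabilizer of $A$.

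Let $Z\subseteq\Omega\setminus K_A$ be compact. There is $\ell$ such that each $T\in Z$ contains a point $p_T\in T_A$ that is moved at most $\ell$ by each basis element. To see this, take a point of bounded displacement and project it to the axis of $a_1$. The trees $T_A$ range over a compact subset of the outer space of $A$. So the orbit maps $a\mapsto ap_T$, for $a\in A$, are quasi-isometric embeddings with uniform constants.

Suppose that $g$ stabilizes $A$, and that $T$ and $gT$ lie in $Z$. Then $g^{-1}$ has a representative $\psi$ with $\psi(A)=A$, such that some $q\in T_A$ is moved at most $\ell$ by the elements $\psi(a_i)$ and $\psi(b)$. After composing $\psi$ with conjugation by an element of $A$, we have $d(q,p_T)\le1$. These elements then move $p_T$ at most $\ell+2$. So the $\psi(a_i)$ have bounded word length.

We have $\psi(b)=vb^{\pm1}w$ with $v,w\in A$, and this word is reduced. By bounded backtracking \cite[Lemma~3.1]{GJLL98}, the point $vp_T$ lies within $N\ell$ of the segment $[p_T,\psi(b)p_T]$. So $v$ moves $p_T$ a bounded distance, and then so does $w$. This leaves finitely many possibilities for $\psi$.
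\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Let $\Sigma$ be the finite set of spheres $\sigma$ such that $W_\sigma$ meets $L$. By Theorem~\ref{balls} and ($\Lambda$2), there is a map $v:X^{(k)}\to X^{(k)}$ of bounded displacement such that
\begin{equation}\label{generic}
\Lambda(v(y))\text{ misses }K_{B_1},\dots,K_{B_m}\text{ and }K_{A_\sigma},\quad\text{for all }y\in X^{(k)}\text{ and }\sigma\in\Sigma .
\end{equation}

A $j$-simplex of $Y(M_{N,0})$ with $j\le k$ has stabilizer commensurable to $G_{N-1-j,\,2j+2}$. By Proposition~\ref{path}, the trivial subgroup is $(k-j)$-avoidable in this group. So Lemma~\ref{covering} applies with $P=1$. It gives a constant $D$ and maps $e_n:X^{(k)}\to X^{(k)}$ that miss the $n$-ball around $T_0$, such that for each $x$ there is $\sigma$ with $x\in W_\sigma$ and $e_n(x)\in N_D(W_\sigma)$.

We claim that $u=v\circ e_n$ works for $n$ large. If not, by \eqref{generic} there are points $x_n\in L$ such that $\Lambda(ve_n(x_n))\not\subseteq N_\eps(\Lambda(x_n))$, for infinitely many $n$. After passing to a subsequence, the sphere $\sigma\in\Sigma$ associated to $x_n$ and $e_n$ does not depend on $n$. Write $A=A_\sigma$.

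The points $ve_n(x_n)$ stay at bounded distance from $W_\sigma$ and leave every compact set. So $ve_n(x_n)=g_ny_n$, where the $y_n$ stay in a compact set and $g_n\to\infty$ in the stabilizer of $\sigma$. After passing to a further subsequence, the set $Z=\Lambda(y_n)$ does not depend on $n$. By \eqref{generic}, the set $g_nZ$ misses $K_A=g_nK_A$, so $Z$ misses $K_A$. By Lemma~\ref{proper}, for large $n$ we have
$$\Lambda(ve_n(x_n))=g_nZ\subseteq N_\eps(K_A)\subseteq N_\eps(\Lambda(x_n)),$$
a contradiction.
\end{proof}

\section{The boundary has dimension between $N-2$ and $2N-4$.}

\subsection{The upper bound}

\begin{prop}\label{upper}
We have $\dim\dFF\le 2N-4$.
\end{prop}

\begin{proof}
The space $Z=\dFF$ is separable and metrizable, and it is finite-dimensional by \cite{BHW}. Let $d_Z$ be a visual metric, comparable to $e^{-a(\cdot|\cdot)}$ for some $a>0$. Since $\dim(Z\times[0,1])=\dim Z+1$ \cite{Mor75}, it is enough to show that $\dim(Z\times[0,1])\le 2N-3$.

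For $(\xi,s)\in Z\times[0,\infty)$, choose a vertex $p(\xi,s)\in FF_N$ whose distance to $o$ and whose Gromov product with $\xi$ both equal $s$, up to a uniform error. By hyperbolicity, $Z\times[0,\infty)$ is covered by open sets on which $p$ has uniformly bounded diameter. Refine this to a locally finite cover of finite multiplicity, and map to its nerve by a partition of unity. Map the nerve to $X$, skeleton by skeleton, using Lemma~\ref{fill}. We get a continuous map $F:Z\times[0,\infty)\to X$ such that $\pi F$ is at bounded distance from $p$. So there is $C$ such that whenever $F(\xi,s)$ and $F(\xi',s')$ lie in the open star of one vertex of $X$,
\begin{equation}\label{box}
|s-s'|\le C\qquad\text{and}\qquad d_Z(\xi,\xi')\le Ce^{-as}.
\end{equation}

Let $\mathcal U$ be a finite open cover of $Z\times[0,1]$, which we equip with the maximum metric. Since $[0,1]$ is compact, there is a $1$-Lipschitz function $\eps:Z\to(0,1]$ such that the open $\eps(\xi)$-ball around any point $(\xi,t)$ lies in a member of $\mathcal U$. For $\lambda>0$, define
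$$F_\lambda(\xi,t)=F\big(\xi,\lambda(1+t)/\eps(\xi)\big).$$
Suppose that $F_\lambda$ maps $(\xi,t)$ and $(\xi',t')$ into one open star. Write $\eps=\eps(\xi)$ and $\eps'=\eps(\xi')$, and let $s,s'$ be the corresponding second arguments of $F$. If $\lambda$ is large, independently of $\xi$, then \eqref{box} gives
$$|\eps-\eps'|\le d_Z(\xi,\xi')\le Ce^{-a\lambda/\eps}\le\eps^2/10 ,$$
and therefore
$$|t-t'|=\frac{|s\eps-s'\eps'|}{\lambda}\le\frac{|s-s'|\,\eps'}{\lambda}+\frac{s\,|\eps-\eps'|}{\lambda}\le\frac{2C\eps}{\lambda}+\frac{\eps}{5}<\eps .$$
So the preimages of the open stars refine $\mathcal U$. They form a cover of multiplicity at most $\dim X+1=2N-2$.
\end{proof}

\subsection{The lower bound}

Let $\iota$ be the automorphism of $F_N=\langle a_1,\dots,a_N\rangle$ that inverts $a_1$ and fixes the other generators. Its fixed subgroup is $B=\langle a_2,\dots,a_N\rangle$.

\begin{lemma}\label{free}
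The involution $\iota$ acts freely on $\dFF$.
\end{lemma}

\begin{proof}
If $\iota$ fixes $\xi$, then it fixes a point $T$ of the simplex $\Delta_\xi$. The scaling factor is $1$ because $\iota$ has order $2$. So there is an isometry $J$ of $T$ with $Jg=\iota(g)J$ for all $g\in F_N$. The isometry $J^2$ is equivariant, so it is the identity. The fixed set of $J$ is then a nonempty $B$-invariant subtree, and it contains $T_B$.

The tree $T$ is indecomposable, and $T_B$ is simplicial, so $T_B\neq T$. Hence there is $g\notin B$ such that $T_B\cap gT_B$ contains a nondegenerate arc. This arc is fixed by $J$ and by $gJg^{-1}$, and so by their product $\iota(g)g^{-1}$. Arc stabilizers in $T$ are trivial, so $\iota(g)=g$. This contradicts $g\notin B$.
\end{proof}

\begin{proof}[Proof of Theorem~2]
We claim that if $\dFF$ is $m$-connected, then $\dim\dFF\ge m+1$. By connectivity, there is a map $S^{m+1}\to\dFF$ that intertwines the antipodal map and $\iota$. Its image $Q$ is compact, and $\iota$ acts freely on it by Lemma~\ref{free}. If $\dim Q\le m$, then $Q$ maps equivariantly to the nerve of a fine invariant cover, which is a free $\mathbb Z/2$-complex of dimension at most $m$. This nerve maps equivariantly to $S^m$, contradicting the Borsuk--Ulam theorem. The claim follows.

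By Theorem~1 and the claim, $\dim\dFF\ge N-2$. By Proposition~\ref{upper} and the claim, $\dFF$ is not $(2N-4)$-connected.
\end{proof}

\appendix
\section{Proving that a subgroup is avoidable: two criteria}\label{sec-app}

We prove Lemmas~\ref{fibration} and~\ref{covering}. In this appendix $G$ is of type F, and we write $X$ for $X_G$. By cocompactness and contractibility, a map $X^{(k)}\to X$ of bounded displacement is homotopic to the inclusion by a homotopy with bounded tracks. So to construct a push it is enough to construct its final map.

\begin{lemma}\label{criterion}
A subgroup $P\le G$ is $k$-avoidable if and only if for every $R$ there is $R'\ge R$ such that for $0\le j\le k$, every map $S^{j-1}\to X\setminus N_{R'}(P)$ extends to a map $D^j\to X\setminus N_R(P)$.

In that case, the final map of an $R$-push off $P$ can be taken to be $P$-equivariant, and equal to the inclusion outside finitely many $P$-orbits of simplices.
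\end{lemma}

For $j=0$, the condition means that $X\setminus N_R(P)$ is nonempty.

\begin{proof}
Suppose that $h$ is an $R$-push off $P$, of size $D$. Let $R'=R+D+1$. Move a given sphere into $X^{(k)}$, fill it there, and apply $h_1$ to the filling. The tracks of the boundary miss $N_R(P)$, so they can be added as a collar.

Conversely, choose radii $R=R_k\le\dots\le R_0$ with $R_{j-1}=(R_j)'$. We define a $P$-equivariant map $u$ that sends $X^{(j)}$ outside $N_{R_j}(P)$, by induction on $j$. On simplices that miss $N_{R_0}(P)$, let $u$ be the inclusion. The others form finitely many free $P$-orbits, and we fill one simplex in each orbit using the hypothesis. The resulting map has bounded displacement.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{covering}]
The group $G_\Delta$ acts cocompactly on $W_\Delta$. We have $W_\Delta\subseteq W_{\Delta'}$ when $\Delta'$ is a face of $\Delta$. We first prove the following.

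\smallskip\noindent\textit{Claim.} For every $D$ there is $D'\ge D$, such that for every $R$ there is $R'\ge R$ with the following property. For all $\Delta$ and all $j\le k-\dim\Delta$, every map $S^{j-1}\to N_D(W_\Delta)\setminus N_{R'}(P)$ extends to a map $D^j\to N_{D'}(W_\Delta)\setminus N_R(P)$.

\smallskip
Fix $\Delta$, and let $H\le G_\Delta$ be a subgroup of finite index and of type F. The inclusion $N_D(W_\Delta)\to X$ factors through $X_H$, up to an $H$-equivariant homotopy. Choose $D'$ so that this homotopy and the image of $X_H$ lie in $N_{D'}(W_\Delta)$. There are finitely many $G$-orbits of simplices $\Delta$, so one $D'$ works for all of them.

For each $R$, the set $N_R(P)\cap N_{D'}(W_\Delta)$ lies in a bounded neighborhood of $P\cap H$. So Lemma~\ref{criterion}, applied to $P\cap H\le H$, provides $R'$ for this $\Delta$. Only finitely many $P$-orbits of simplices $\Delta$ are such that $N_{D'}(W_\Delta)$ meets $N_R(P)$, and for the others any filling in $N_{D'}(W_\Delta)$ will do. This proves the claim.

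Choose $D_0\le\dots\le D_k$ with $D_0=0'$ and $D_j=(D_{j-1})'$. These do not depend on $R$. Given $R$, use the claim to choose $R=R_k\le\dots\le R_0$, so that spheres in $N_{D_{j-1}}(W_\Delta)\setminus N_{R_{j-1}}(P)$ can be filled in $N_{D_j}(W_\Delta)\setminus N_{R_j}(P)$ in the stated range.

A $j$-simplex $e$ of the barycentric subdivision of the domain of $f$ is a chain $s_0\subset\dots\subset s_j$. Let $\Delta(e)=f(s_0)$. Then $e\subseteq W_{\Delta(e)}$ and $j\le k-\dim\Delta(e)$. If $e'$ is a face of $e$, then $W_{\Delta(e')}\subseteq W_{\Delta(e)}$. So we can construct a $P$-equivariant map $u$, by induction on $j$, with
$$u(e)\subseteq N_{D_j}(W_{\Delta(e)})\setminus N_{R_j}(P).$$
As before, we let $u$ be the inclusion on simplices that miss $N_{R_0}(P)$, so $u$ has bounded displacement. For the last assertion of the lemma, take $D=D_k$, and for $x\in e$ take any vertex $\sigma$ of $\Delta(e)$.
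\end{proof}

\begin{proof}[Proof of Lemma~\ref{fibration}]
After passing to subgroups of finite index, we may assume that $K$, $G$ and $Q$ are of type F. Let $\bar P$ be the image of $P$, and let $q:X\to X_Q$ be an equivariant map. The distance from a point $x$ to $KP$ is large if and only if the distance from $q(x)$ to $\bar P$ is large.

The group $K$ acts cocompactly on the preimage of any closed ball of $X_Q$. So, as in the previous proof, this preimage is nullhomotopic in the preimage of a larger ball, with uniform control on the radius. Subdividing and extending over skeleta gives the following lifting property. There is $C$ such that for every finite complex $L$ of dimension at most $k+1$ and every map $v:L\to X_Q$, any lift of $v$ over a subcomplex extends to a map $u:L\to X$ with $d(qu,v)\le C$.

(i) Project a sphere that is far from $KP$, fill it far from $\bar P$ by Lemma~\ref{criterion}, and lift the filling. By Lemma~\ref{criterion}, the group $KP$ is $k$-avoidable, and so is $P$.

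(ii) The case $k=-1$ only says that $P$ has infinite index, so assume $k\ge0$. Given $R$, choose $R'$ such that the $C$-neighborhood of $q(X\setminus N_{R'}(KP))$ misses $q(N_R(KP))$. By (i) and Lemma~\ref{criterion}, there is a $KP$-equivariant map $u:X^{(k+1)}\to X$ of bounded displacement that sends $X^{(k)}$ outside $N_{R'}(KP)$.

There are finitely many $P$-orbits of $(k+1)$-simplices $e$ such that $u(e)$ meets $N_R(P)$. For such an $e$, the elements $\kappa\in K$ for which $\kappa u(e)$ meets $N_R(P)$ form finitely many cosets $(P\cap K)\kappa$. Choose $\kappa\in K$ outside these cosets. The maps $u|_{\partial e}$ and $\kappa u|_{\partial e}$ have the same projection to $X_Q$. By the lifting property, they are homotopic outside $N_R(KP)$. Replace $u|_e$ by this homotopy on a collar of $\partial e$, and by $\kappa u|_e$ on the rest of $e$. Doing this $P$-equivariantly gives a map $X^{(k+1)}\to X\setminus N_R(P)$ of bounded displacement.
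\end{proof}

\end{document}
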